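\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill\rule{4pt}{8pt}\bigbreak}
\newcommand{\claim}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\GF}{\mathrm{GF}}

\title{Small families of matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\cM$ be a minor-closed class of matroids representable over a fixed finite field. We show that the number of
unlabelled $n$-element members of $\cM$ is either at most $c^n$, or $n^{\Theta(n)}$, or $p^{(1/4+o(1))n^2}$ for some prime power $p$.
The first outcome holds exactly when $\cM$ omits some graphic matroid and some cographic matroid. This extends to matroids the
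theorem that proper minor-closed classes of graphs are small. It also follows that every proper minor-closed class of binary matroids has only $n^{O(n)}$
members with $n$ elements. The proofs do not use the matroid minors structure theorem.
\end{abstract}

\section{Introduction}

We follow Oxley~\cite{oxley} for matroid terminology. A class is {\em minor-closed} if it is nonempty and closed under isomorphism and taking minors.
Norine, Seymour, Thomas and Wollan~\cite{nstw} proved that a proper minor-closed class of graphs has at most $n!c^n$ labelled simple members with $n$ vertices.
Amini, Fomin and Saurabh~\cite{amini} (see also~\cite{dvorak}) strengthened this as follows.

\begin{thm}\label{graphs}
Each proper minor-closed class of graphs has at most $c^n$ simple $n$-vertex members up to isomorphism, where $c$ depends only on the class.
\end{thm}

Chudnovsky, Loebl and Seymour~\cite{cls} found a short proof of \ref{graphs}, and studied how much of it survives when minors are replaced by subdivisions.
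Here we keep the minor relation and enlarge the objects. How many members can there be in a minor-closed class of matroids representable over a finite field?

The obvious extension of \ref{graphs} is false. The graphic matroids form a proper minor-closed class of binary matroids, and superexponentially many of them
have $n$ elements; the same goes for their duals. We shall see that these are the only obstructions, and that beyond them the count can jump only once more.

\begin{thm}\label{main}
Let $\cM$ be a minor-closed class of $\GF(q)$-representable matroids, and let $f(n)$ be the number of $n$-element members of $\cM$ up to isomorphism.
Then exactly one of the following holds:
\begin{itemize}
\item $\cM$ omits some graphic matroid and some cographic matroid, and there exists $c$ such that $f(n)\le c^n$ for all $n$;
\item $\cM$ contains all graphic matroids or all cographic matroids, and there exists $c$ such that $n^{(1-o(1))n}\le f(n)\le n^{cn}$ for all $n\ge 2$;
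\item for some prime power $p$, $\cM$ contains all $\GF(p)$-representable matroids, and $f(n)=p^{(1/4+o(1))n^2}$.
\end{itemize}
\end{thm}

The substance lies in the first two upper bounds. They give:

\begin{thm}\label{cliques}
For all $q,t$ there exists $c$ such that, up to isomorphism, at most $c^n$ $\GF(q)$-representable matroids with $n$ elements have neither $M(K_t)$ nor $M(K_t)^*$ as a minor.
\end{thm}

\begin{thm}\label{prime}
If $q$ is prime, every minor-closed class of $\GF(q)$-representable matroids, other than the class of all of them, has at most $n^{O(n)}$ members with $n$ elements.
\end{thm}

Statement \ref{cliques} contains \ref{graphs}. To see this, take a simple $n$-vertex graph $G$ with no $K_t$ minor, and add a vertex adjacent to all others.
The cycle matroid of the new graph has $O(n)$ elements and excludes $M(K_{t+1})$ and $M(K_5)^*$; and this matroid, together with the set of new edges, determines $G$.
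By passing to fundamental graphs, \ref{prime} also implies that every proper pivot-minor-closed class of bipartite graphs has at most $n^{O(n)}$ members with $n$ vertices.
Representability cannot be dropped from \ref{cliques}, because the number of spikes is doubly exponential; see~\cite{pendavingh} for counting in
classes of general matroids.

The three outcomes in \ref{main} are governed by the growth rate theorem of Geelen, Kung and Whittle~\cite{gkw}, stated in \ref{growth} below, which bounds the number of points
of a member in terms of its rank. Some counting bounds follow from that theorem and general results about hereditary classes of graphs.
For binary matroids, a theorem of Alon, Balogh, Bollob\'as and Morris~\cite{abbm} gives $2^{O(n^{2-\varepsilon})}$ in \ref{prime}, and
a theorem of Bonnet, Duron, Sylvester and Zamaraev~\cite{bdsz} about linear neighbourhood complexity gives $2^{O(n\log^2n)}$ in \ref{cliques}.
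We know of no better published bounds. Linear neighbourhood complexity is necessary for a hereditary class to be small~\cite{szz}, but cubic graphs show that it is not sufficient;
so a proof of \ref{cliques} must make further use of the freedom to change basis.
Geelen, Gerards and Whittle~\cite{ggw} have announced a structure theorem for minor-closed classes of $\GF(q)$-representable matroids, from which one would expect bounds like ours to follow.
To our knowledge its proof has not appeared in full, and we make no use of it.

We have not determined the exponent in the second outcome of \ref{main}. We expect that $f(n)=n^{(1+o(1))n}$ there.

The third outcome and the lower bounds are straightforward, and are handled in section~\ref{sec:dense}. The bound $n^{cn}$ is proved in section~\ref{sec:trees}, and
the bound $c^n$ in sections~\ref{sec:pieces} and~\ref{sec:small}.

\section{Matrices}

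Fix $\F=\GF(q)$ and a minor-closed class $\cM$ of $\F$-representable matroids, and let $\cM^*$ be the class of their duals.
Let $h(r)$ and $h^*(r)$ be the maximum number of elements in a simple member of rank at most $r$ of $\cM$ and of $\cM^*$ respectively.
The growth rate theorem~\cite{gkw} says:

\begin{thm}\label{growth}
There exists $c$ such that one of the following holds:
\begin{itemize}
\item $h(r)\le cr$ for all $r$;
\item $h(r)\le cr^2$ for all $r$, and $\cM$ contains all graphic matroids;
\item for some prime power $p$, $h(r)\le cp^r$ for all $r$, and $\cM$ contains all $\GF(p)$-representable matroids.
\end{itemize}
\end{thm}

For upper bounds it suffices to count representations. A {\em represented matroid} $M$ on a finite set $E$ is specified by a subspace of $\F^E$, whose members are
the {\em cycles} of $M$. The vectors orthogonal to all cycles are {\em cocycles}, and duality exchanges the two. The circuits of $M$ are the minimal nonempty supports of cycles.
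We write $M\in\cM$ if the underlying matroid belongs to $\cM$. An isomorphism is a bijection of ground sets that preserves the space of cycles.

A vector is {\em in} $Z\subseteq E$ if its support is a subset of $Z$, and we regard vectors on $Z$ as vectors on $E$ by padding with zeros.
The cycles of $M|Z=M\setminus(E\setminus Z)$ are the cycles of $M$ in $Z$. The cycles of $M.Z=M/(E\setminus Z)$ are the restrictions to $Z$ of the cycles of $M$; these form the
orthogonal complement in $\F^Z$ of the cocycles in $Z$. The set $Z$ is a union of components of $M$ if and only if the restriction to $Z$ of every cycle is a cycle.
We also need Tutte's theorem (see~\cite{oxley}) that if $M$ is connected and $e\in E$, then one of $M\setminus e$, $M/e$ is connected.

For each basis $X$ of $M$ there is a unique matrix $A$, with rows indexed by $X$ and columns by $E\setminus X$, such that the cycles form the kernel of $[I\ A]$.
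We call $A$ a {\em standard matrix} of $M$. Its rows and columns are its {\em lines}, and we identify them with the elements of $M$.
Removing a row contracts an element, and removing a column deletes one; every minor arises in this way from some standard matrix. The dual has standard matrix $-A^T$.
Let $G(A)$ be the bipartite graph on the lines of $A$ whose edges are the nonzero entries. Its components correspond to those of $M$.

Let $\cA$ be the set of all standard matrices of members of $\cM$. It is closed under taking submatrices. By changing basis we see that
it is closed under inverting a nonsingular matrix, and under {\em eliminating} a nonsingular square submatrix $B$, that is, replacing
$\left[\begin{smallmatrix}B&P\\Q&R\end{smallmatrix}\right]$ by $R-QB^{-1}P$.
Since minors of members of $\cM$ are in $\cM$, we have:

\begin{thm}\label{points}
Let $A\in \cA$, and consider the columns of $[I\ A]$ modulo the span of some of them. At most $(q-1)h(\rho)$ distinct nonzero vectors among them lie in any one subspace of dimension $\rho$.
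\end{thm}

\section{Dense classes}\label{sec:dense}

\begin{thm}\label{graphic}
There are at least $n^{(1-o(1))n}$ pairwise nonisomorphic graphic matroids with $n$ elements.
\end{thm}
\Proof
Take a wheel with $k=\lfloor n/\log n\rfloor$ vertices, and add $n-2k+2$ edges, keeping the graph simple. This can be done in $n^{(1-o(1))n}$ ways, and each isomorphism type
occurs at most $k!=2^{O(n)}$ times. The graphs are 3-connected, so by Whitney's theorem nonisomorphic ones have nonisomorphic cycle matroids. This proves \ref{graphic}.~\bbox

The next proof uses a known variant of the Sauer--Shelah lemma (compare~\cite{daniely}), which we derive for completeness.

\begin{thm}\label{quadratic}
If the third outcome of \ref{growth} holds, then $\cM$ has $p^{(1/4+o(1))n^2}$ members with $n$ elements, up to isomorphism.
\end{thm}
\Proof
Let $r=\lfloor n/2\rfloor$. Consider the $r\times(n-r)$ matrices over $\GF(p)$ in which the first row is all ones and the first $p$ columns are the vectors
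$(1,\alpha,\ldots,\alpha)$ for $\alpha\in\GF(p)$. After contracting all rows but the first and the $i$th, column $j$ is parallel to the column of $\alpha$ if and only if the $(i,j)$ entry is $\alpha$.
So these matrices give $p^{(r-1)(n-r-p)}$ different labelled matroids, and dividing by $n!$ yields the lower bound.

For $\cF\subseteq \F^N$, a {\em box} of $\cF$ consists of a set $I$ of coordinates and a $(p+1)$-subset $T_i$ of $\F$ for each $i\in I$, such that every member of $\prod_{i\in I}T_i$
is the restriction of a member of $\cF$.
\claim{1}{$|\cF|\le \sum p^{N-|I|}$, where the sum is over all boxes of $\cF$.}
This is clear if $N=0$. Otherwise let $\cF'$ be the projection of $\cF$ onto the first $N-1$ coordinates, and for each $(p+1)$-subset $T$ of $\F$ let $\cF_T$ be the set of $z$ with $\{z\}\times T\subseteq\cF$.
Since $e\le p+\binom{e}{p+1}$ for every integer $e\ge0$, we have $|\cF|\le p|\cF'|+\sum_T|\cF_T|$. Each box of $\cF'$ is a box of $\cF$, and each box of $\cF_T$ becomes one when we append $T$.
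So (1) follows by induction.

\medskip
Now let $\cF$ be the set of $r\times(n-r)$ matrices in $\cA$, for any $r$. Choose $t$ with $(p+1)^t>1+(q-1)h(t)$. No box includes all the positions in $t$ rows and $(p+1)^t$ columns,
since we could then make those columns distinct on those rows, contrary to \ref{points}. By the K\H{o}v\'ari--S\'os--Tur\'an theorem~\cite{kst}, every box has $o(n^2)$ coordinates, and so there are $2^{o(n^2)}$ boxes.
By (1), $|\cF|\le p^{n^2/4+o(n^2)}$. This proves \ref{quadratic}.~\bbox

\section{Trees}\label{sec:trees}

In this section we prove the upper bound in the second outcome of \ref{main}.
A {\em tree of depth $m$ and width $b$ in $\F^r$} is a nonempty set $\cT$ of $r\times m$ matrices from $\cA$, written as sequences of columns, with the following property.
For every $(x_1,\ldots,x_m)\in\cT$ and $1\le s\le m$, there are at least $b$ vectors $y$ such that $(x_1,\ldots,x_{s-1},y)$ is an initial segment of a member of $\cT$.
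We denote the set of these vectors by $S_s$; it depends only on $x_1,\ldots,x_{s-1}$.

The main step is the following. As in Mader's argument~\cite{mader} for finding dense minors of graphs, we contract an element whenever doing so causes little damage.
When it would cause much damage, we learn that many later columns have alternatives differing from them in the direction of that element.

\begin{thm}\label{deeptree}
Suppose that $h(r)=O(r^2)$. Then there exist $K$ and $\varepsilon>0$ such that, if $m\ge 64$ and $r\le\varepsilon m$, there is no tree of depth $m$ and width $m^K$ in $\F^r$.
\end{thm}
\Proof
Choose $k\ge1$ with $1+(q-1)h(k+1)\le 2^{k-6}$. Let $K=k+2$, $w=4(k+q^k)$ and $\varepsilon=1/(4w+4)$, and suppose that $\cT$ is such a tree.

Let $(x_1,\ldots,x_m)\in \cT$ and $I\subseteq\{1,\ldots,m\}$. Let $U_t$ be the span of the vectors $x_i$ with $i\in I$ and $i<t$, and let $U_t(H)$ be the span of $U_t$ and the vectors $x_i$ with $i\in H$.
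A vector is {\em old at time $t$} if it is congruent modulo $U_t$ to one of $0,x_1,\ldots,x_{t-1}$. An index $t$ is {\em new} if $x_t$ is not old at time $t$.

Fix $s$. For $t=1,\ldots,s$ we shall define some disjoint subsets of $S_s$, the {\em blocks at time $t$}. Each has a {\em label} $H\subseteq\{1,\ldots,t-1\}$ with $|H|\le k$, and:
\begin{itemize}
\item a block with label $H$ has at least $2^{|H|}$ members, all in the same coset of $U_t(H)$, and all in different cosets of $U_t$;
\item if $|H|<k$, different blocks with label $H$ lie in different cosets of $U_t(H)$.
\end{itemize}
At time 1 the blocks are the singletons, with empty labels. Let $t<s$, and let $B$ be a block at time $t$ with label $H$. Say that $t$ {\em strikes} $B$ if $x_t\in U_t(H)$.
Say that $t$ {\em links} $B$ if it does not strike $B$, and $|H|<k$, and some other block with label $H$ lies in the same coset of $U_t(H\cup\{t\})$ as $B$. The blocks at time $t+1$ are obtained as follows.
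\begin{itemize}
\item If $t\in I$, discard every block that $t$ strikes or links.
\item If $t\notin I$, take each maximal set of linked blocks with a common label $H$ that lie in a common coset of $U_t(H\cup\{t\})$, and replace it by its union, with label $H\cup\{t\}$.
\end{itemize}
All other blocks are kept. Let us check the two properties. If $t\in I$, a surviving block has $x_t\notin U_t(H)$, so its members stay in different cosets of $U_{t+1}$;
and the second property holds because surviving blocks are not linked. If $t\notin I$, then $U_{t+1}=U_t$, and each union is formed from at least two blocks lying in different cosets of $U_t(H)$; so again both properties hold.

Say that $y\in S_s$ is {\em predictable} if it is old at time $s$ and belongs to a block at time $s$. The set of predictable vectors depends only on $I$ and $x_1,\ldots,x_{s-1}$.
\claim{1}{For every choice of $I$ and $s$, at most $|S_s|/32$ members of $S_s$ are predictable.}
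There are at most $m^k$ labels of size less than $k$. The vectors in blocks with a given such label lie in different cosets of $U_s$, so at most $m$ of them are old.
This accounts for at most $m^{k+1}\le|S_s|/64$ vectors. A block whose label has size $k$ has at least $2^k$ members, and modulo $U_s$ they are distinct and lie in a subspace of dimension at most $k+1$.
By \ref{points}, at most $2^{k-6}$ of them are old. This proves (1).
\claim{2}{For every member of $\cT$, we can choose $I$ so that $x_s$ is predictable for at least $m/2$ values of $s$.}
Say that $t$ {\em hits} $s$ if $t<s$ and $t$ strikes or links a block of $S_s$ containing $x_s$ at time $t$. This depends on $I$ only through $I\cap\{1,\ldots,t-1\}$.
So we may define $I$ recursively, putting $t\in I$ if and only if $x_t\notin U_t$ and $t$ hits at most $w$ indices. Then $|I|\le r$, and so the block containing $x_s$ is discarded for at most $wr$ values of $s$.

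We claim that each $s$ is hit by at most $k+q^k$ new indices outside $I$. At most $k$ of them link its block, since each such index is added to the label.
Let $H$ be the last label of the block containing $x_s$. If $t$ strikes this block, then $x_t$ is congruent modulo $U_t$ to a linear combination of the vectors $x_i$ $(i\in H)$.
If $t<t'$ give the same combination, then $x_{t'}$ is congruent to $x_t$ modulo $U_{t'}$, and $t'$ is not new. So at most $q^k$ new indices strike the block, which proves the claim.

Every new index outside $I$ hits more than $w$ indices. Hence there are at most $r+m(k+q^k)/w=r+m/4$ new indices in total.
If $x_s$ is not predictable, then $s$ is new or the block of $x_s$ was discarded; and this happens for at most $(w+1)r+m/4\le m/2$ values of $s$. This proves (2).

\medskip
Choose a member of $\cT$ at random, taking each $x_s$ in turn uniformly from $S_s$. By (1), for each fixed $I$, the probability that at least $m/2$ of its columns are predictable is at most $2^m32^{-m/2}$.
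There are $2^m$ choices of $I$, and $4^m32^{-m/2}<1$, contrary to (2). This proves \ref{deeptree}.~\bbox

To remove the hypothesis $r\le\varepsilon m$ we restrict to a random set of rows, using the next lemma.

\begin{thm}\label{project}
For all $K\ge 0$ and $0<\theta\le1$ there exists $K'$ with the following property. Let $m\ge\max(r,8q+8)$, and let $S\subseteq\F^r$ with $|S|\ge m^{K'}$.
For each $X\subseteq\{1,\ldots,r\}$ let $\Lambda_X\subseteq \F^X$ with $|\Lambda_X|\le m^K$. Let $X$ be random, containing each index independently with probability $\theta$.
Then for some $y\in S$, the probability that $y|X\in\Lambda_X$ is at most $1/4$.
\end{thm}
\Proof
Choose $K'$ with $\theta K'\ge\max(2K+2,64)$. Let $y\in S$ be uniformly random and independent of $X$. Let $\pi_j(y)$ be the fraction of the members of $S$ agreeing with $y$ before
coordinate $j$ that also agree with it at $j$, and let $\ell_j=-\log_m\pi_j(y)$. Then $\sum_j\ell_j=\log_m|S|\ge K'$.

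The probability that some $\ell_j$ exceeds 2 is at most $rq/m^2\le q/m$. Given $y$ with every $\ell_j\le2$, the sum $\ell_X=\sum_{j\in X}\ell_j$ has mean $\mu\ge\theta K'$ and variance at most $2\mu$.
So by Chebyshev's inequality, $\ell_X<K+1$ with probability at most $8/\mu\le1/8$.

For fixed $X$ and $a\in\F^X$, the sum of $\prod_{j\notin X}\pi_j(y)$ over all $y\in S$ with $y|X=a$ is at most 1, as we see by summing over one coordinate at a time, starting with the last.
Hence the probability that $y|X=a$ and $\ell_X\ge K+1$ is at most $m^{-K-1}$. Altogether, $y|X\in\Lambda_X$ with probability at most $q/m+1/8+1/m\le1/4$. This proves \ref{project}.~\bbox

The potential function in the next proof is borrowed from Littlestone's analysis of online learning~\cite{littlestone}.

\begin{thm}\label{notree}
Suppose that $h(r)=O(r^2)$. Then there exist $K',m_0$ such that, if $m\ge\max(r,m_0)$, there is no tree of depth $m$ and width $m^{K'}$ in $\F^r$.
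\end{thm}
\Proof
Let $K,\varepsilon$ be as in \ref{deeptree}, let $\theta=\varepsilon/8$, let $K'$ be as in \ref{project}, and let $m_0=\max(128,8q+8)$. Suppose that $\cT$ is such a tree.
Call a set $X$ of rows {\em small} if $|X|\le\varepsilon m/2$. The random set of \ref{project} is small with probability at least $3/4$, by Markov's inequality.

Let $X$ be small, and let $B\in\cA$ have row set $X$. Define $d(B)$ to be the greatest depth of a tree of width $m^K$ in $\F^X$ all of whose members $C$ satisfy $[B\ C]\in\cA$.
By \ref{deeptree}, $0\le d(B)<\lceil m/2\rceil$. If $[B\ y]\in\cA$ then $d([B\ y])\le d(B)$. Equality holds for fewer than $m^K$ vectors $y$,
since otherwise their trees could be combined into a tree of depth $d(B)+1$ for $B$.

By \ref{project} we can therefore choose $x_s\in S_s$ for $s=1,\ldots,m$ in turn so that, for each $s$, the following holds with probability at least $1/2$: the set $X$ is small, and
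appending $x_s|X$ to the matrix $(x_1|X,\ldots,x_{s-1}|X)$ strictly decreases $d$. Consequently, for some small $X$ the value of $d$ decreases at least $m/2$ times, which is impossible. This proves \ref{notree}.~\bbox

We deduce:

\begin{thm}\label{factorial}
If $h(r)$ and $h^*(r)$ are both $O(r^2)$, there exists $c$ such that for all $n\ge2$, at most $n^{cn}$ represented matroids on $\{1,\ldots,n\}$ belong to $\cM$.
\end{thm}
\Proof
Let $K',m_0$ satisfy \ref{notree} for both $\cM$ and $\cM^*$. Let $a(r,m)$ be the number of $r\times m$ matrices in $\cA$, and let $m\ge\max(r,m_0)$.
Start with all these matrices. As long as there is a member $A$ and an index $s$ such that fewer than $m^{K'}$ members agree with $A$ outside column $s$, remove all of those members.
There are at most $m\cdot a(r,m-1)$ steps. If anything remained it would be a tree of depth $m$ and width $m^{K'}$, contrary to \ref{notree}.
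Hence $a(r,m)\le m^{K'+1}a(r,m-1)$.

By duality, $a(r,m)\le r^{K'+1}a(r-1,m)$ if $r\ge\max(m,m_0)$. It follows that $a(r,n-r)\le q^{m_0^2}n^{(K'+1)n}$ for all $r$. Since there are at most $2^n$ choices of a basis, this proves \ref{factorial}.~\bbox

\section{Pieces}\label{sec:pieces}

From here until the end of the proof of \ref{small}, we assume that $c\ge1$ is an integer such that $(q-1)h(r)\le cr$ and $(q-1)h^*(r)\le cr$ for all $r$. Thus the bound in \ref{points} is at most $c\rho$,
and it holds for rows as well as columns. This section contains three lemmas.

For the first we need Haussler's packing lemma~\cite{haussler} (see also~\cite[section 5.3]{matousek}), in the following form. Let $\cF$ be a family of subsets of an $N$-set, such that for all $m\ge1$ each $m$-set has at most $am$
different intersections with members of $\cF$. If every two members of $\cF$ differ in more than $K\ge1$ elements, then $|\cF|\le a'(1+N/K)$, where $a'$ depends only on $a$.
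It was applied to matroids in the same way by Davies, Hatzel, Knauer, McCarty and Ueckerdt~\cite{girth}.

\begin{thm}\label{short}
There exists $c'$ such that for all $K\ge1$ and every $M\in\cM$ with $n$ elements, the cycles with support of size at most $K+2$ span a subspace of codimension at most $c'(1+n/K)$ in the space of all cycles.
The same holds for cocycles.
\end{thm}
\Proof
Take a standard matrix with row set $X$, and a maximal set of columns that pairwise differ in more than $K$ rows. View each column as a subset of $X\times\F$.
By \ref{points} and the packing lemma, at most $c'(1+n/K)$ columns are chosen, for a suitable constant $c'$. Every other column differs from a chosen one in at most $K$ rows,
which gives a cycle with support of size at most $K+2$; and these cycles are linearly independent. The statement for cocycles follows by duality. This proves \ref{short}.~\bbox

\begin{thm}\label{images}
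Let $N$ be a connected represented matroid, and let $\tau$ be a linear map of rank $\rho$ defined on its cycles. Among the images of the cycles whose supports are circuits, there are
$\rho(\rho+1)/2$ nonzero vectors, no two parallel.
\end{thm}
\Proof
Take a standard matrix $A$, and order its columns $y_1,\ldots,y_m$ so that each after the first has a common neighbour in $G(A)$ with an earlier one. Let $z_i$ be the cycle that is 1 at $y_i$ and zero at the other columns.
Fix $j$. For each $i\le j$, take a shortest path between $y_j$ and $y_i$ in the graph obtained from $G(A)$ by deleting $y_{j+1},\ldots,y_m$. This path is induced.
So, up to scaling, exactly one nonzero combination of the cycles $z_l$ corresponding to its columns vanishes on its rows, and all its coefficients are nonzero. By uniqueness, the support of this cycle is a circuit.

The $j$ cycles so obtained all involve $z_j$. They span the same space as $z_1,\ldots,z_j$, as we see by ordering the columns by distance from $y_j$.
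Suppose that the span of $\tau(z_1),\ldots,\tau(z_{j-1})$ has dimension $d-1$ and does not contain $\tau(z_j)$. Then the images of these $j$ cycles lie outside that span, and $d$ of them are linearly independent.
Summing over $d=1,\ldots,\rho$ proves \ref{images}.~\bbox

Let $A\in\cA$. A {\em piece} is a nonempty set of lines, listed in some order, that induces a connected subgraph of $G(A)$. Pieces are {\em anticomplete} if they are disjoint and no edge of $G(A)$ joins them.
Let $H$ be a set of lines. The {\em trace} of a line outside $H$ is the vector of its entries in the lines of $H$. The {\em type over $H$} of a piece disjoint from $H$ consists of the submatrix
on the piece (recording which of the listed lines are rows) and the list of the traces of its lines.

\begin{thm}\label{types}
For every $\ell\ge1$ there exists $b$ such that, for all $A\in\cA$ and every set $H$ of lines, any family of pairwise anticomplete pieces, disjoint from $H$ and each with at most $\ell$ lines,
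has at most $b(|H|+1)$ types over $H$.
\end{thm}
\Proof
For $\ell=1$ this follows from \ref{points}, and we use induction on $\ell$. There are only boundedly many matrices with $\ell$ lines. So we may assume that all the pieces have $\ell\ge2$ lines and
the same submatrix $W$, and have different types. We use the same names for corresponding lines of different pieces.

Let $u,v$ be two leaves of a spanning tree of $G(W)$. Form a bipartite graph with a vertex for each type of $Z\setminus\{u\}$ and a vertex for each type of $Z\setminus\{v\}$, as $Z$ ranges over the pieces, and with an edge for each piece.
This graph is simple, and by the inductive hypothesis it has $O(|H|+1)$ vertices. Let $D$ be sufficiently large in terms of $c$. It suffices to show that there is no connected subgraph $\Gamma$ with minimum degree at least $D$.

Suppose there is one, and remove all lines except those of $H$ and of the pieces in $\Gamma$. Since $\Gamma$ is connected, each line of $W$ other than $u,v$ has the same trace in all these pieces.
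Thus the vertices on one side of $\Gamma$ can be identified with distinct traces of $u$, and those on the other side with distinct traces of $v$.
\claim{1}{We may assume that $G(W)$ is a path with ends $u,v$, with two or three vertices.}
Choose an induced path between $u$ and $v$, and remove the other lines from each piece. If the path has at least four vertices, eliminate in each piece the entry joining its second and third vertices.
This shortens the path by two, and keeps the pieces anticomplete and with equal submatrices. It adds a vector to the traces of the first and fourth vertices, but the vectors added are the same in every piece. So $\Gamma$ is unchanged, and we may repeat. This proves (1).
\claim{2}{The path does not have three vertices.}
Suppose it does. By duality we may assume that $u,v$ are columns. Eliminating the entry joining $u$ to the middle vertex replaces the trace $Q$ of $v$ by $Q+\lambda P$, where $P$ is the trace of $u$, and $\lambda\ne0$ is the same in all pieces.
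Let $V_1,V_2,V_3$ be the sets of all the vectors $P$, $Q$ and $Q+\lambda P$ respectively, and let $V_1\cup V_2$ span a space of dimension $\rho\ge1$. By \ref{points}, each $V_i$ has at most $c\rho+1\le2c\rho$ members.

Select each member of each $V_i$ independently with probability $\theta=1/(12c)$. Since $\Gamma$ has minimum degree at least $D$, each member of $V_1$ or $V_2$ is spanned by two selected vectors, except with probability at most $(1-\theta^2)^D$.
The selected vectors and the exceptional ones span the whole space. Hence $\rho\le (3\theta+2(1-\theta^2)^D)\,2c\rho$, which is false for large $D$. This proves (2).

\medskip
So we may assume that each piece consists of a column $u$ and a row $v$, meeting in an entry $\alpha\neq 0$. Let $D'=(D/2-1)/(2c^2)-1$.
\claim{3}{There is a matrix $A_0$, and a bipartite graph $\Gamma'$ on its lines with minimum degree at least $D'$, such that $A_0+\alpha^{-1}J\in\cA$ whenever $J$ is the $0/1$ matrix of a set of edges of $\Gamma'$.}
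Delete from $\Gamma$ any vertex that is a zero vector; at least $(D/2-1)|V(\Gamma)|$ edges remain. List the vertices on one side in order of decreasing degree, and keep those not spanned by their predecessors.
By \ref{points}, at least $j/c$ of the first $j$ are kept, for every $j$; so at least a fraction $1/c$ of the edges survive. Do the same on the other side. What remains has a subgraph of minimum degree at least $2D'+2$,
and the vertices on each side of it are linearly independent. By Hall's theorem we can reserve distinct edges of this subgraph, one incident with each vertex. Among the unreserved edges there is a subgraph $\Gamma'$ of minimum degree at least $D'$.

Let $P$ be the matrix whose columns are the traces of $u$ in $\Gamma'$, and let $Q$ be the matrix whose rows are the traces of $v$ in $\Gamma'$. Remove lines from $H$ so that $P$ and $Q$ become square and nonsingular.
For each vertex of $\Gamma'$, keep from its reserved piece just the line with that trace. Given $J$, eliminate the pieces corresponding to its edges, and remove all remaining lines of pieces. We obtain the matrix
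$$\begin{bmatrix}B-\alpha^{-1}PJQ&P\\Q&0\end{bmatrix}\in\cA,$$
where $B$ is the submatrix on $H$. Its inverse has the submatrix $-P^{-1}BQ^{-1}+\alpha^{-1}J$. This proves (3).

\medskip
By duality we may assume that $A_0$ has $m$ columns and at most $m$ rows; and $m\ge D'>4$. Choose $k$ with $2^k>c(k+1)+1$. Keep each row independently with probability $1/(8c)$.
If $D$ is large, there is an outcome in which at most $m/(4c)$ rows are kept, and at least $m/2$ columns each have at least $k$ kept neighbours in $\Gamma'$.
Go through these columns in turn, choosing the entries of $J$ so that, on the kept rows, each column of $A_0+\alpha^{-1}J$ differs from the earlier ones. This is possible, because each column has $2^k$ variants lying in a space of dimension at most $k+1$,
and by \ref{points} they are not all among the earlier columns. But now \ref{points} gives $m/2\le m/4+1$, a contradiction. This proves \ref{types}.~\bbox

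\section{From sparse classes to small classes}\label{sec:small}

The proof of \ref{graphs} in~\cite{cls} shrinks a graph by a constant factor, either by deleting twins or by contracting edges between vertices of small degree; and either step can be undone in only exponentially many ways.
We follow the same plan, but we need substitutes for the two operations. For $\eta>0$, a represented matroid $M$ with $n$ elements is {\em $\eta$-reducible} if $M$ or $M^*$ has the first property below, or $M$ has the second:
\begin{itemize}
\item there is a set $R$ of at least $\eta n$ elements, and a minor of $M\setminus R$ with distinct components $Y_e$ $(e\in R)$, such that for each $e\in R$ some cycle of $M$ in $Y_e\cup\{e\}$ is nonzero at $e$;
\item in some standard matrix there are at least $2\eta n$ pairwise anticomplete pieces, arranged in pairs, such that the two pieces in each pair have the same type over the set of all lines not in these pieces.
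\end{itemize}
We call these reductions of the {\em first} and {\em second kind}.

\begin{thm}\label{reduce}
There exists $\eta>0$ such that every $M\in\cM$ with at least $1/\eta$ elements is $\eta$-reducible.
\end{thm}
\Proof
Suppose not. Then for each integer $k\ge1$ there exists $M\in\cM$ with $n\ge k$ elements that is not $(1/k)$-reducible. All sets and families below depend on $k$, and we suppress this in the notation.
They are {\em negligible} if their size is $o(n)$, {\em large} if their size is at least $\eta n$ for some constant $\eta>0$, and {\em bounded} if their size is bounded independently of $k$.
We pass to a subsequence finitely many times without comment. Thus we may assume that anything we consider is either negligible or large, and that when a large family is divided into boundedly many parts, one of them is large.
It suffices to find a large reduction of either kind.

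A {\em system} consists of a minor $N$ of $M$, obtained by removing a negligible set, and a large family of disjoint nonempty subsets of $E(N)$, of uniformly bounded size.
A family of disjoint sets is {\em free} in $N$ if every cycle of $N$ in their union is a sum of cycles each in one of the sets, and the same holds for cocycles.
\claim{1}{Every system can be made free by passing to a large subfamily and a further minor.}
Take a maximal free subfamily $\cJ$, with union $J$. If $\cJ$ is large we are done, so we assume it is negligible. For each other member $Z$, either some cycle in $Z\cup J$ has a restriction to $Z$ that is not a cycle, or the same holds for cocycles.
By duality we may assume the former for a large subfamily. Keep this subfamily, and contract $J$. For each remaining $Z$, the space of cycles in $Z$ grows strictly, and the space of cocycles in $Z$ is unchanged.
Since these spaces have bounded dimension, this can be repeated only boundedly many times. This proves (1).

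\medskip
For $Z\subseteq Z'\subseteq E(N)$, say that $Z'$ {\em covers} $Z$ if every cycle of $N$ agrees on $Z$ with a cycle in $Z'$, and every cocycle agrees on $Z$ with a cocycle in $Z'$.
If so, then $Z'$ also covers $Z$ in every minor of $N$ whose ground set includes $Z'$.
\claim{2}{Given a free system, we can pass to a large subfamily and a further minor, and enlarge each member $Z$ to a set that covers $Z$, so that the enlarged sets form a system.}
Let the members be $Z_1,\ldots,Z_m$. By \ref{short} there is a constant $K$ such that the cycles of $N$ with support of size at most $K$ span a subspace of codimension at most $m/4$, and the same holds for cocycles. Call these cycles and cocycles {\em short}.
Since the family is free, the space of restrictions of cycles to $\bigcup Z_i$ is the direct sum of the spaces of restrictions to the sets $Z_i$.
A subspace of codimension at most $m/4$ in a direct sum projects onto all but at most $m/4$ of the summands. The same applies to cocycles. So for at least $m/2$ values of $i$, we can choose at most $|Z_i|$ short cycles whose restrictions to $Z_i$ span those of all cycles,
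and at most $|Z_i|$ short cocycles with the analogous property. Keep only these $i$, and let $V_i$ be the union of $Z_i$ and the supports of the vectors chosen for it.

Next we find a negligible set $T$ and a large subfamily for which the sets $V_i\setminus T$ are pairwise disjoint. Start with $T=\emptyset$, and take a maximal subfamily with this property. If it is negligible, discard it and add its sets $V_i$ to $T$.
This makes every other set $V_i\setminus T$ smaller, and so it happens only boundedly many times. Having found $T$, discard the at most $|T|$ members $Z_i$ that meet $T$.

Choose at most $|T|$ members such that the restrictions to $T$ of their chosen cycles span the restrictions to $T$ of all the chosen cycles. Discard these members, and contract their sets $V_i\setminus T$.
Among the members that are left, do the same for cocycles, deleting instead of contracting. Now let $z$ be a cycle chosen for a surviving member $Z_i$. By subtracting a combination of the cycles of the first discarded group, we obtain a cycle that agrees with $z$ on $V_i\setminus T$,
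and otherwise is nonzero only on contracted elements. So the restriction of $z$ to $V_i\setminus T$ is a cycle of the new minor. The same argument works for cocycles, and hence $V_i\setminus T$ covers $Z_i$. This proves (2).

\medskip
Let $g=2q^{4c}$. Start with $N=M$ and the family of all singletons, and apply (1) and (2) alternately. We obtain a minor $N$ and a free system in which each member is the last term of a chain
$$Z^0\subseteq Z^1\subseteq\cdots\subseteq Z^{g+3},$$
where $|Z^0|=1$ and each $Z^{j+1}$ covers $Z^j$. Choose a standard matrix of $M$ that yields one of $N$ when the negligible set $H=E(M)\setminus E(N)$ is removed, and let $H_0$ be the set of rows in $H$.
For each member, let $K_j$ be the ground set of the component of $N|Z^j$ that includes $Z^0$.
\claim{3}{We may assume that $|K_g|>g$ for every member.}
Suppose that for a large subfamily, some $K_j$ is a component of $N$. These sets are pairwise anticomplete pieces of bounded size, and outside themselves they have neighbours only in $H$.
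By \ref{types} they have a negligible number of types over $H$. Pairing pieces of equal type gives a large reduction of the second kind.

So we may assume that no $K_j$ is a component of $N$. For $j<g$, some cycle of $N$ therefore has a restriction to $K_j$ that is not a cycle. Since $Z^{j+1}$ covers $Z^j$, there is such a cycle in $Z^{j+1}$,
and so $K_{j+1}\ne K_j$. This proves (3).

\medskip
For each member, put $Z=K_g$ and $Y=K_{g+2}$.
\claim{4}{$Y$ covers $Z$, and $Y$ is included in one component of $N.Z^{g+3}$.}
First we show that for each $j<g+3$, every cocircuit of $N$ included in $Z^j$ lies in one component of $N|Z^{j+1}$. Let $w$ be a cocycle with this cocircuit as its support, and let $C$ be a component meeting the cocircuit.
For every cycle $z$ in $Z^{j+1}$, the restriction $z|C$ is a cycle, and so $w|C$ is orthogonal to $z$. Since $Z^{j+1}$ covers $Z^j$, it follows that $w|C$ is orthogonal to all cycles of $N$. So it is a cocycle, and $w|C=w$ as required.
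By duality, every circuit of $N$ included in $Z^j$ lies in one component of $N.Z^{j+1}$. Since $N|Y$ is connected, this gives the second assertion.

Every cycle of $N$ agrees on $Z$ with a cycle in $Z^{g+1}$, and hence with a cycle in $K_{g+1}\subseteq Y$. Every cocycle agrees on $Z$ with a cocycle in $Z^{g+1}$. The latter is a sum of cocycles whose supports are cocircuits included in $Z^{g+1}$,
and those that meet $Z$ lie in $Y$, by what we just showed. This proves (4).
\claim{5}{We may assume that for every member, the cycles of $M$ in $Y$ have codimension less than $2c$ among the cycles of $N$ in $Y$, and the same holds for cocycles.}
Let $v_e$ $(e\in E(M))$ be the columns of $[I\ A]$, where $A$ is our standard matrix. For a cycle $z$ of $N$ in $Y$, let $\tau(z)=\sum_{e\in Y}z_ev_e$.
This vector is spanned by $H_0$, and it is zero if and only if $z$ is a cycle of $M$.

Choose a maximal collection of cycles $z_1,\ldots,z_m$ of $N$, in the sets $Y$ of different members, such that the support of each $z_i$ is a circuit $C_i$, and the vectors $\tau(z_i)$ are nonzero and pairwise nonparallel.
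Choose $e_i\in C_i$. Since the system is free, the union of the sets $C_i\setminus\{e_i\}$ is independent in $N$; so its span in $M$ meets the span of $H_0$ only in zero.
When we contract this union in $M$, each $v_{e_i}$ becomes a nonzero multiple of $\tau(z_i)$. By \ref{points}, at most $c\rho$ of the vectors $\tau(z_i)$ lie in any subspace of dimension $\rho$. In particular $m\le c|H_0|$, which is negligible.

Discard the $m$ members involved. For any other member, let $\tau$ have rank $\rho$ on the cycles of $N|Y$. By maximality, every nonzero image of a cycle of $N|Y$ supported on a circuit is parallel to some $\tau(z_i)$.
So \ref{images} gives $\rho(\rho+1)/2\le c\rho$, and hence $\rho<2c$. For cocycles, apply the same argument to $M^*$ and $N^*$, using in place of $Y$ the component of $N.Z^{g+3}$ provided by (4), and then restrict attention to the cocycles in $Y$. This proves (5).
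\claim{6}{We may assume that for every member there exists $e\in Z$ such that some cycle of $M$ in $Y$ and some cocycle of $M$ in $Y$ are nonzero at $e$.}
Let $T$ be the set of elements of $Z$ at which all cycles of $M$ in $Y$ vanish. By (4) and (5), the restrictions to $T$ of the cycles of $N$ form a space of dimension less than $2c$.
So the cocycles of $N$ in $T$ have codimension less than $2c$ in $\F^T$; and by (5) again, the cocycles of $M$ in $T$ have codimension less than $4c$. If $|T|>q^{4c}$, then two unit vectors are congruent modulo the latter space,
and so $M$ has a cocycle whose support is a two-element subset $\{e,e'\}$ of $T$.

Suppose this happens for a large subfamily, and let $R$ be the set of the elements $e$. In a standard matrix of $M^*\setminus R$, at least half of the elements $e'$ are rows, or at least half are columns. Removing all other lines gives a minor in which each of these elements is a component.
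This is a large reduction of the first kind. So we may assume that $|T|\le q^{4c}$ for every member, and the same for the set defined dually. Since $|Z|>2q^{4c}$ by (3), this proves (6).

\medskip
For each member choose $e$ as in (6). By Tutte's theorem, one of $(N|Y)\setminus e$, $(N|Y)/e$ is connected, and we may assume that the same one is connected throughout a large subfamily. Let $R$ be the set of the elements $e$ for this subfamily.
Since the system is free, the restriction $N'$ of $N$ to the union of the corresponding sets $Y$ is the direct sum of the matroids $N|Y$.
In the first case the sets $Y\setminus\{e\}$ are the components of $N'\setminus R$, which is a minor of $M\setminus R$. In the second they are the components of $(N'/R)^*$, which is a minor of $M^*\setminus R$.
In either case (6) gives a large reduction of the first kind, a contradiction. This proves \ref{reduce}.~\bbox

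\begin{thm}\label{small}
If $h(r)$ and $h^*(r)$ are both $O(r)$, there exists $C$ such that for all $n$, at most $C^n$ represented matroids with $n$ elements belong to $\cM$, up to isomorphism.
\end{thm}
\Proof
Let $a(n)$ be the number of them, and let $\eta$ be as in \ref{reduce}. Let $M\in\cM$ have $n\ge1/\eta$ elements.

Suppose that $M$ has a reduction of the first kind. We may assume that the minor has no components except the sets $Y_e$, and that the cycle for $e$ takes the value 1 at $e$.
These cycles and the cycles of $M\setminus R$ span the cycles of $M$. So $M$ is determined up to isomorphism by $M\setminus R$, the choice of the minor, and one coefficient for each element of the minor.
Given $M\setminus R$, there are at most $(3q)^n$ possibilities. The same holds when $M^*$ has such a reduction.

Suppose that $M$ has a reduction of the second kind, and remove one piece from each pair. Then $M$ is determined up to isomorphism by the resulting minor, its basis of rows, and the union $S$ of the remaining pieces:
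those pieces are the components of the subgraph induced on $S$, and we recover the matrix by duplicating each of them. Given the minor, there are at most $4^n$ possibilities.

It follows that
$$a(n)\le \bigl(2(3q)^n+4^n\bigr)\sum_{m\le(1-\eta)n}a(m)\le (9q)^n\sum_{m\le(1-\eta)n}a(m).$$
Choose $C$ such that $C^\eta\ge18q$, and $a(n)\le C^n$ for all $n<1/\eta$. By induction, $a(n)\le(9q)^n2^nC^{(1-\eta)n}\le C^n$ for all larger $n$. This proves \ref{small}.~\bbox

It remains to put the parts together.

\bigskip
\noindent{\bf Proof of \ref{main}.}\ \
The three estimates for $f(n)$ are incompatible, so at most one outcome holds. Apply \ref{growth} to $\cM$ and to $\cM^*$.
If $\cM$ satisfies the third outcome of \ref{growth}, then \ref{quadratic} gives the third outcome of \ref{main}. So we assume it does not. Then neither does $\cM^*$, because the class of $\GF(p)$-representable matroids is closed under duality and has exponential growth.
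Thus $h(r)$ and $h^*(r)$ are both $O(r^2)$. If $\cM$ contains all graphic matroids or all cographic matroids, the second outcome of \ref{main} follows from \ref{graphic} and \ref{factorial}.
Otherwise $h(r)$ and $h^*(r)$ are both $O(r)$, by \ref{growth}, and the first outcome follows from \ref{small}. This proves \ref{main}.~\bbox

Statement \ref{cliques} is the first outcome of \ref{main}. For \ref{prime}, note that if all $\GF(p)$-representable matroids are $\GF(q)$-representable, then $\GF(p)$ is a subfield of $\GF(q)$; so when $q$ is prime, the third outcome occurs only for the class of all $\GF(q)$-representable matroids.

\end{document}
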